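# Optimal cutting exponents over P-minimal fields and function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a cutting lemma with the optimal exponent in every dimension. It holds for definable families over any P-minimal field, and for quantifier-free definable families over any valued field with finite residue field. It follows that in a P-minimal field, such as $\mathbb Q_p$, a formula with $d$ parameter variables has VC density at most $d$. This settles a question of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko, who proved the bound $2d-1$. It also follows that the Szemerédi–Trotter bound holds, up to a logarithmic factor, over $\mathbb F_q((t))$ and over every finitely generated field of positive characteristic.

## 1. Introduction

We treat two settings together.

- **(P)** $K$ is a P-minimal field [HM]. That is, $K$ is an expansion of a $p$-adically closed field, and in every elementarily equivalent structure the definable subsets of the line are semialgebraic. A subset of $K^n$ is *tame* if it is definable with parameters. Definable Skolem functions are not assumed.
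- **(V)** $K$ is a nontrivially valued field, of any characteristic, with finite residue field. A subset of $K^n$ is *tame* if it is a Boolean combination of sets $\{v(f)\le v(g)\}$, where $f,g$ are polynomials over $K$. In particular, algebraic sets are tame.

Setting (V) includes $\mathbb F_q((t))$ and, for a suitable valuation, every infinite finitely generated field [BM].

For $E\subseteq K^d\times K^{d'}$ write $E_y=\{x:(x,y)\in E\}$. A set *crosses* $\Delta$ if it meets $\Delta$ without containing it. Logarithms are to base 2.

**Theorem 1.1.** *Let $E\subseteq K^d\times K^{d'}$ be tame. There is a constant $C$ such that, for every finite $Y\subseteq K^{d'}$ and every real $r\ge1$, the space $K^d$ is covered by at most*
$$C\,r^d\log^C(2r)$$
*sets, each crossed by $E_y$ for at most $|Y|/r$ elements $y\in Y$.*

*In setting (P), the covering sets come from one definable family, independent of $Y$ and $r$. In that setting, a fixed nonempty definable set $X\subseteq K^d$ has such covers with $r^{\dim X}$ in place of $r^d$.*

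**Theorem 1.2 (VC density).** *In setting (P), let $X\subseteq K^d$ be nonempty and definable, and let $E\subseteq K^d\times K^{d'}$ be definable. For $Y\subseteq K^{d'}$ of size $N\geq 1$, the number of sets $\{y\in Y:(x,y)\in E\}$ with $x\in X$ is at most*
$$C\,N^{\dim X}\log^C(2N),$$
*where $C$ depends only on $X$ and $E$. For every $X$, some $E$ attains the exponent $\dim X$. In particular, the VC density function of every P-minimal theory is $\operatorname{vc}(d)=d$.*

**Theorem 1.3 (Zarankiewicz's problem).** *Let $E\subseteq K^d\times K^{d'}$ be tame and let $a,a'\ge1$. Put $e=\min(a,d')$ and assume $de>1$. Let $P\subseteq K^d$ and $Q\subseteq K^{d'}$ have sizes $m,n\ge 1$. Suppose $E\cap(P\times Q)$ contains no product of an $a$-element set and an $a'$-element set. Then*
$$|E\cap(P\times Q)|\le C\Big(m^{\frac{e(d-1)}{de-1}}\,n^{\frac{d(e-1)}{de-1}}+m+n\Big)\log^C(m+n),$$
*where $C$ depends only on $K,E,a,a'$.*

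**Corollary 1.4.** *In setting (V) there is $C=C(K)$ such that $m$ points and $n$ lines in $K^2$ have at most*
$$C\,(m^{2/3}n^{2/3}+m+n)\log^C(m+n)$$
*incidences. Moreover, every finite $A\subseteq K$ with $|A|\ge2$ satisfies*
$$\max(|A+A|,|AA|)\ge \frac{|A|^{5/4}}{C\log^C|A|}.$$

### Previous results

**VC density.** Karpinski and Macintyre asked for linear bounds on VC density over $\mathbb Q_p$. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko [ADHMS, Theorem 1.2] proved the bound $2d-1$, using definable Skolem functions. They obtained the same bound for the subanalytic expansion, and left open whether it is optimal.

The optimal value $d$ was known for an additive reduct of $\mathbb Q_p$ [Bob] and for algebraically closed valued fields [BP]. The latter result does not cover the power predicates of $\mathbb Q_p$. Theorem 1.2 gives the optimal value for all P-minimal fields.

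**Cuttings.** Chernikov, Galvin and Starchenko [CGS] derived cuttings from distal cell decompositions. Anderson [And] obtained the exponent $3d-2$ for $\mathbb Q_p$ and its subanalytic expansion, with corresponding Zarankiewicz bounds. Theorem 1.1 lowers $3d-2$ to $d$. When $a\ge d'$, the exponents in Theorem 1.3 are those that Fox, Pach, Sheffer, Suk and Zahl [FPSSZ] proved, up to an $\varepsilon$, for real semialgebraic graphs.

**Positive characteristic.** Bays and Martin [BM] proved incidence bounds with a power saving in setting (V). Tartarotti [Tar] made the saving independent of the residue field. For points and lines she obtained $O(m^{8/9}n^{5/9}+m+n)$, which is $O(n^{13/9})$ when $m=n$. Lewko [Lew] proved the bound $O(m^{2/3}n^{2/3}+m+n+mn/p)$ in every field of characteristic $p$, but for fixed $p$ its last term has the trivial order.

Corollary 1.4 replaces $13/9$ by $4/3$. This exponent is optimal over $\mathbb F_q(t)$, as the following example from [BM] shows. Let $V_k$ be the set of polynomials of degree less than $k$. Take the points $V_k\times V_{2k}$ and the lines with slope in $V_k$ and intercept in $V_{2k}$. These are $q^{3k}$ points and $q^{3k}$ lines with $q^{4k}$ incidences.

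The sum-product exponent $5/4$ improves the exponent $6/5$ of Bloom and Jones [BJ] for $\mathbb F_q((t))$. In characteristic zero, Corollary 1.4 was already known.

We do not know whether the logarithmic factors can be removed. We also do not claim that our covers form distal cell decompositions in the strict sense of [CGS].

### The method

Cubides Kovacsics, Darnière and Leenknegt [CDL] obtain a cell decomposition in P-minimal fields without Skolem functions. They use projections with finite fibres, split those fibres, and carry definable functions through an induction on dimension. Our argument has similar features, but is quantitative and treats many functions at once. Its central notion is *alignment*: on each cell, all but a few of the functions fall into boundedly many classes modulo additive constants.

The main step trades a field variable for a value-group variable. Suppose there are $M$ functions and we allow $s$ exceptions per cell. Each function has boundedly many centres in the last variable. Around a given point, take the smallest ball containing centres of more than $s$ functions, and say it contains centres of about $k$ functions. In dimension $n+1$ we then make three choices.

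1. Choose a centre in this ball from a sample of size about $M/k$.
2. Choose one of about $(M/k)^n$ cells in the other variables. Alignment leaves only $O(k)$ functions to be handled.
3. For these functions, use the radius of the ball as the last coordinate. This needs about $(k/s)^{n+1}$ cells.

The product is $(M/s)^{n+1}$ for every $k$. Sampling at a rate matched to $k$ is in the spirit of Clarkson and Shor [CS].

## 2. Centres and labels

### 2.1. The ambient structure

We work in a valued field $F\supseteq K$ with value group $\Gamma$, valuation ring $\mathcal O$ and maximal ideal $\mathfrak m$. The valuation is written additively, and $\Gamma_\infty=\Gamma\cup\{\infty\}$. Definable sets may lie in imaginary sorts.

**In (P)**, let $F=K$ and fix a uniformizer $\pi$, with $v(\pi)=1$. For each $j\ge 1$ there is a definable homomorphism $\operatorname{ac}_j:F^\times\to(\mathcal O/\pi^j\mathcal O)^\times$ extending reduction on units [CL, Lemma 1.3].

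**In (V)**, let $\mathbb F_q$ be the residue field of $K$, and let $F$ be the algebraic closure of $K$ with an extension of the valuation. We choose a homomorphism $\operatorname{ac}:F^\times\to(\mathcal O/\mathfrak m)^\times$ extending reduction on units, with $\operatorname{ac}(K^\times)\subseteq\mathbb F_q^\times$.

Such a map exists. The group $\mathbb F_q^\times$ is a finite pure subgroup of $K^\times/(1+(\mathfrak m\cap K))$, hence a direct summand. This defines $\operatorname{ac}$ on $K^\times$, and therefore on $K^\times\mathcal O^\times$. It extends to $F^\times$ because $(\mathcal O/\mathfrak m)^\times$ is divisible.

If $\beta\ne0$ has degree at most $\ell$ over $K$, then $\beta^{\ell!}$ is an element of $K^\times$ times a unit of $K(\beta)$. Hence $\operatorname{ac}(\beta)^{\ell!}\in\mathbb F_{q^{\ell!}}$. Thus:

$$\text{ac takes finitely many values on the elements of degree}\le\ell\text{ over }K.\tag{1}$$

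We regard $F$ as a three-sorted structure (field, value group, residue field) with $v$, $\operatorname{ac}$, and a constant for each element of the residue field.

We use the following known results.

- **(F1)** In both settings, every definable subset of $\Gamma^c$ is definable with parameters in the pure ordered group, and the same holds in elementary extensions. This group is a $\mathbb Z$-group in (P) [Clu] and is divisible in (V) [HH].
- **(F2)** In a P-minimal field, every definable subset of $K\times\Gamma$ is definable in the pure valued field [CD, Theorem C].
- **(F3)** Pure $p$-adically closed fields have definable Skolem functions [vdD]. For semialgebraic $g:K\to K$, the line has a finite partition into cells with the following properties [Den]. Each cell has a centre $c$ and is defined by conditions on $v(t-c)$ and $\operatorname{ac}_j(t-c)$ for some $j$. On the cell, $v(g(t))$ depends only on $v(t-c)$.
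- **(F4)** Algebraically closed valued fields with an angular component eliminate field quantifiers, in all characteristics [HH, Theorem 1].
- **(F5)** P-minimal fields and pure algebraically closed valued fields are NIP, so their definable families have finite VC dimension (see [HM, ADHMS]).
- **(F6)** Given a set system of bounded VC dimension on a finite set $I$, and $0<k<|I|$, some subset of $I$ of size $O\big((|I|/k)\log(2|I|/k)\big)$ meets every member with more than $k$ elements [HW].

A *ball* is a set $B(\alpha,\rho)=\{t\in F:v(t-\alpha)\ge\rho\}$ with radius $\rho\in\Gamma_\infty$. In particular, singletons are balls. Let $\mathbb B$ be the set of balls. The smallest ball containing $B(\alpha,\rho)$ and $B(\alpha',\rho')$ has radius $\min(\rho,\rho',v(\alpha-\alpha'))$.

A point of $F^a\times\Gamma^c$, or of $F^a\times\Gamma^c\times\mathbb B$, is *rational* if its $F^a$-coordinate lies in $K^a$. In (P) every point is rational.

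### 2.2. Centres

Without Skolem functions, the centres of a cell decomposition need not be definable. We use finite sets of balls instead.

**Lemma 2.1.** *Let $f:(F^a\times\Gamma^c)\times F\to\Gamma_\infty$ be definable over $K$. There are an integer $\ell$, an ideal $\mathfrak a$ of $\mathcal O$, and a $K$-definable assignment $z\mapsto\Sigma(z)$ of nonempty sets of at most $\ell$ balls, with the following properties.*

1. *If $t\in F$, $u\in F^\times$, and $t+u\mathfrak m$ contains no member of $\Sigma(z)$, then $f(z,\cdot)$ is constant on $t+u\mathfrak a$.*
2. *In (P), $\mathfrak a=\pi^{\tau+1}\mathcal O$ for some integer $\tau\ge0$.*
3. *In (V), $\mathfrak a=\mathfrak m$ and $\Sigma$ is definable in the pure valued field. The members of $\Sigma(z)$ are singletons. For rational $z$, their elements have degree at most $\ell$ over $K$.*

*Proof in (V).* By (F4), the graph of $f$ is defined by a formula without field quantifiers. Let $x$ be the field part of $z$. The field variables occur only through the vanishing, valuation and angular component of finitely many polynomials $g(x,t)$ over $K$.

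Let $\Sigma(z)$ consist of $\{0\}$ and the singletons of the roots of those $g(x,\cdot)$ that are nonzero polynomials. If $\alpha\notin t+u\mathfrak m$ and $t'\in t+u\mathfrak m$, then $(t'-\alpha)/(t-\alpha)\in1+\mathfrak m$. Factoring the polynomials gives property 1. Property 3 is clear.

*Proof in (P).* Fix $z$. By (F2) and (F3), $f(z,\cdot)=v\circ g$ for a semialgebraic function $g$. Taking the centres in (F3), we get a finite set $S\subseteq K$ and an integer $\tau\ge 0$ such that:

> if a ball of finite radius $\rho$ misses $S$, then $f(z,\cdot)$ is constant on each of its subballs of radius $\rho+\tau$.

This also holds in every elementary extension. By compactness we may take $\tau$, and a bound on $|S|$, independent of $z$.

Call a ball of finite radius $\rho$ *marked* if $f(z,\cdot)$ is nonconstant on one of its subballs of radius $\rho+\tau$. Call a singleton marked if all larger balls around it are marked. This notion is definable uniformly in $z$. Every ball containing a marked ball is marked, and every marked ball meets $S$.

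Suppose $\alpha\in S$ lies in a marked ball. Then it lies in a smallest one, say $A_\alpha$, because by (F1) a nonempty definable initial segment of $\Gamma$ either is $\Gamma$ or has a maximum. Every marked ball contains some $A_\alpha$. Hence there are at most $|S|$ minimal marked balls, and every marked ball contains one.

Let $\Sigma(z)$ consist of $\{0\}$ and the minimal marked balls. If the ball $t+u\mathfrak m$ contains no member of $\Sigma(z)$, it is unmarked. This gives property 1. ∎

### 2.3. Labels

Fix $\mathfrak a$ and $\Sigma$ as in Lemma 2.1, and put $\Lambda=\mathcal O/\mathfrak a$. In (P) write $\operatorname{ac}=\operatorname{ac}_{\tau+1}$. In both settings $\mathfrak m/\mathfrak a$ is finite.

Let $A$ be a ball and $\gamma\in\Gamma$. Choose $\alpha\in A$, and choose $u$ with $v(u)=\gamma$ and $\operatorname{ac}(u)=1$. Say that $\gamma$ is *admissible* for $A$ if $A\subseteq\alpha+u\mathfrak a$. In that case every smaller value is also admissible, and we put
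$$A[\gamma,\mu]=\alpha+u\mu\qquad(\mu\in\Lambda),$$
viewing $\mu$ as a coset in $\mathcal O$. This set does not depend on $\alpha$, by admissibility. It does not depend on $u$, which is determined up to a factor in $1+\mathfrak a$. The sets $A[\gamma,\mu]$ partition $B(\alpha,\gamma)$ into cosets of $u\mathfrak a$.

For $\delta\ge0$ in $\Gamma$, let $\theta_\delta\in\Lambda$ be the class of any element with valuation $\delta$ and angular component 1. Directly from the definition,
$$A[\gamma,\mu]\subseteq A[\gamma-\delta,\theta_\delta\mu].\tag{2}$$

In (P), let $\Sigma^*(z)$ be obtained from $\Sigma(z)$ by replacing each ball of finite radius $\rho$ by its subballs of radius $\rho+\tau+1$. In (V), let $\Sigma^*=\Sigma$. The sets $\Sigma^*(z)$ have bounded size and two further properties.

- **(L1)** If a ball $D$ contains a member of $\Sigma(z)$, then it contains some $A\in\Sigma^*(z)$ such that either $D=A$ is a singleton, or the radius of $D$ is finite and admissible for $A$.
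- **(L2)** There is a finite set $\Lambda_0$ with $\mathfrak m/\mathfrak a\subseteq\Lambda_0\subseteq\Lambda$ such that, if $z$ is rational, $A\in\Sigma^*(z)$ and $A[\gamma,\mu]$ meets $K$, then $\mu\in\Lambda_0$.

Property (L1) is immediate. For (L2) in (P), take $\Lambda_0=\Lambda$. In (V), if $A=\{\alpha\}$ and $t\in K\cap A[\gamma,\mu]$, then $\mu$ is $0$ or $\operatorname{ac}(t-\alpha)$. So (L2) follows from (1).

## 3. Alignment

### 3.1. The inductive statement

A finite list of functions with values in $\Gamma_\infty$ is *$L$-aligned* on a set $\Delta$ if it can be partitioned into at most $L$ classes, each of one of two kinds:

- all functions in the class are identically $\infty$ on $\Delta$;
- all are finite on $\Delta$, and any two differ by a constant there.

The set $\Delta$ is *$(s,L)$-good* for a list if the list is $L$-aligned on $\Delta$ after at most $s$ entries are deleted. We call the deleted entries *exceptional*. Lists may have repetitions. Goodness passes to subsets of $\Delta$.

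A *$K$-family* of sets or functions is a collection defined by one formula over $K$, whose parameters range over some set of tuples from $K$. A finite union of $K$-families is a $K$-family.

Below, $W$ denotes a space $F^a\times\Gamma^c$, and $U$ denotes $W$ or $W\times\mathbb B$. We reorder coordinates freely.

**Definition 3.1.** A $K$-family $\mathcal X$ of subsets of $U$ *has exponent $n$* if, for every $K$-family $\mathcal H$ of functions $U\to\Gamma_\infty$, there are a constant $C$ and a definable family $\mathcal D$ with the following property. Let $X\in\mathcal X$, let $M\ge s>0$ be real, and take any list of at most $M$ members of $\mathcal H$. Then the rational points of $X$ are covered by at most
$$C(M/s)^n\log^C(2M/s)$$
subsets of $X$ that belong to $\mathcal D$ and are $(s,C)$-good for the list.

We say that $W$ has exponent $n$ if $\{W\}$ does. We call the covering sets *cells*. They may overlap.

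In Sections 3 and 4, constants depend only on the families involved. We write "$s$-good" for "$(s,L)$-good with $L$ a constant", and use "aligned" similarly. The symbol $\lesssim$ hides a factor $C\log^C(2M/s)$.

It suffices to produce $2s$-good cells, since we can then replace $s$ by $s/2$. Every cell below is built by one of finitely many fixed formulas from boundedly many earlier cells and parameters. The cells therefore always belong to a fixed definable family.

### 3.2. The value group

The base case is a grid construction; compare the semilinear decompositions in [And].

**Lemma 3.2.** *$\Gamma^c$ has exponent $c$.*

*Proof.* In $\mathbb Z$-groups and in divisible ordered abelian groups, definable sets are Boolean combinations of linear inequalities and congruences, and definable functions are piecewise linear. By (F1) and compactness, there are integers $N,C_0\ge 1$ and a finite nonempty set $\mathcal L$ of integer linear forms with the following property.

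Each $h\in\mathcal H$ has at most $C_0$ *walls* $(\lambda,\delta)\in\mathcal L\times\Gamma$. Suppose a set lies in one coset of $N\Gamma^c$, and $\lambda-\delta$ has constant sign on it for every wall of $h$. Then on that set either $h\equiv\infty$, or $Nh=\lambda'+\delta'$ for some $\lambda'\in\mathcal L$ and $\delta'\in\Gamma$.

Take a list of at most $M$ functions. For each $\lambda\in\mathcal L$, sort the walls $(\lambda,\delta)$ of the listed functions by $\delta$, with multiplicity. Select every $(\lfloor s/|\mathcal L|\rfloor+1)$-th one. In total this selects $O(M/s)$ walls.

Partition $\Gamma^c$ by the signs of the selected walls and by the cosets of $N\Gamma^c$. There are $O((M/s)^c)$ cells, by the usual bound for hyperplane arrangements. That bound applies because the divisible hull of $\Gamma$ is elementarily equivalent to $(\mathbb R,+,<)$. Each cell is defined by a coset condition and at most two inequalities for each $\lambda$.

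On a given cell, for each $\lambda$, at most $s/|\mathcal L|$ walls $(\lambda,\delta)$ have nonconstant sign. Delete the at most $s$ functions to which these walls belong. The others are $(|\mathcal L|+1)$-aligned on the cell. ∎

### 3.3. Finite fibres

The next lemma plays the role that finite choice plays in [CDL]. The functions in the list are themselves used to split the fibres. A related splitting argument appears in [BM].

**Lemma 3.3.** *Suppose $W$ has exponent $n$. Let $\mathcal X$ be a $K$-family of subsets of $W\times\mathbb B$ whose fibres over $W$ have at most $\ell$ elements. Then $\mathcal X$ has exponent $n$.*

*Proof.* We use induction on $\ell$. The case $\ell=0$ is trivial.

Take $X\in\mathcal X$ and a list $(h_i)_{i\in I}$ with $|I|\le M$. For $\Delta\subseteq W$, write $X|_\Delta$ for the part of $X$ over $\Delta$. Say that $i$ *splits* $w$ if $h_i$ is nonconstant on the fibre $X_w$. Let $\nu(w)$ be the number of indices that split $w$.

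Put $\sigma_i(w)=0$ if $i$ splits $w$, and $\sigma_i(w)=\infty$ otherwise. Let $\bar h_i(w)$ be the minimum of $h_i$ on $X_w$, or $\infty$ if the fibre is empty. These functions lie in a fixed $K$-family.

*Points with $\nu(w)\le s$.* Cover the rational points of $W$ by $\lesssim(M/s)^n$ cells that are $s$-good for the list of all $\sigma_i,\bar h_i$. Suppose a cell $\Delta$ contains a point $w$ with $\nu(w)\le s$. Delete the indices that split $w$, and those for which $\sigma_i$ or $\bar h_i$ is exceptional. A remaining index splits no point of $\Delta$, so $h_i$ agrees with $\bar h_i$ on $X|_\Delta$. Thus $X|_\Delta$ is $2s$-good.

*Points with $k<\nu(w)\le2k$, where $k\in\{s,2s,4s,\dots\}$ and $k<M$.* Cover the rational points of $W$ by $\lesssim(M/k)^n$ cells that are $k$-good for the same list. Suppose $\Delta$ contains such a point $w$. Let $J$ consist of the indices that split $w$, and those for which $\sigma_i$ or $\bar h_i$ is exceptional. Then $|J|\le3k$. As before, $(h_i)_{i\notin J}$ is aligned on $X|_\Delta$.

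Since $\nu(w)>k$, some index $j$ splits $w$ and has $\sigma_j$ nonexceptional. This $j$ splits every point of $\Delta$. Consider all fibres of $X$ on which $h_j$ is nonconstant. Let $X'$ consist of the points of these fibres where $h_j$ attains its minimum on the fibre, and let $X''$ consist of their other points.

Then $X|_\Delta\subseteq X'\cup X''$. The sets $X',X''$ lie in a fixed $K$-family with fibres of size at most $\ell-1$. By induction, their rational points are covered by $\lesssim(k/s)^n$ cells that are $s$-good for $(h_i)_{i\in J}$. The intersections of these cells with $X|_\Delta$ are $s$-good for the whole list.

Each $k$ contributes $\lesssim(M/k)^n(k/s)^n=(M/s)^n$ cells, and there are at most $\log(2M/s)$ values of $k$. ∎

## 4. Adding a field variable

**Proposition 4.1.** *If $W$ has exponent $n$ and $W\times\Gamma$ has exponent $n+1$, then $W\times F$ has exponent $n+1$.*

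*Proof.* Let the list be $h_i(w,t)=h(w,t,b_i)$ for $i\in I$. Here $h$ is a fixed $K$-definable function, the $b_i$ are tuples from $K$, and $|I|\le M$. We may assume $|I|>s$, since otherwise the whole space is $s$-good.

Apply Lemma 2.1 to $h$, with $z=(w,b)$. Write $\Sigma_i(w)=\Sigma(w,b_i)$ and $\Sigma_i^*(w)=\Sigma^*(w,b_i)$. For $j\in I$ put
$$X_j=\{(w,A):A\in\Sigma_j^*(w)\}.$$
By Lemma 3.3, the sets $X_j$ lie in a fixed $K$-family with exponent $n$. Likewise the sets $X_j\times\Gamma$ lie in one with exponent $n+1$.

**Step 0: auxiliary functions.** Let $\rho_i(w,A)$ be the largest radius of a ball containing both $A$ and a member of $\Sigma_i(w)$. For $\mu\in\Lambda_0$ define the following functions. Each takes the value $\infty$ when its condition fails.

- $g_i(w,A)=\rho_i(w,A)$, if this value is finite and admissible for $A$.
- $\sigma_{i,\mu}(w,A,\gamma)=0$, if $\gamma$ is admissible for $A$ and $h_i(w,\cdot)$ is constant on $A[\gamma,\mu]$.
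- $H_{i,\mu}(w,A,\gamma)$ is that constant value, if $\sigma_{i,\mu}(w,A,\gamma)=0$.
- $G_{i,\mu}(w,A)=H_{i,\mu}(w,A,g_i(w,A))$, if $g_i(w,A)$ is finite.

Since $\Lambda_0$ is finite, these functions lie in fixed $K$-families. We record two consequences of Lemma 2.1.

**(a)** *If $t\in A[\gamma,\mu]$ and $\rho_i(w,\{t\})\le\gamma$, then $\sigma_{i,\mu}(w,A,\gamma)=0$.*

Indeed, let $v(u)=\gamma$. Then $t+u\mathfrak m$ contains no member of $\Sigma_i(w)$, and $A[\gamma,\mu]=t+u\mathfrak a$.

**(b)** *If $g_i(w,A)$ is finite, $\mu\in\mathfrak m/\mathfrak a$ and $t\in A[g_i(w,A),\mu]$, then $h_i(w,t)=G_{i,\mu}(w,A)$.*

Indeed, let $v(u)=g_i(w,A)$. Since $\mu\in\mathfrak m/\mathfrak a$, the set $t+u\mathfrak m$ contains $A$. If it also contained a member of $\Sigma_i(w)$, we would have $\rho_i(w,A)>v(u)$, which is false. So $h_i(w,\cdot)$ is constant on $t+u\mathfrak a=A[g_i(w,A),\mu]$.

**Step 1: choosing a centre.** For a rational point $(w,t)$, let $\gamma(w,t)$ be the $(\lfloor s\rfloor+1)$-th largest of the values $\rho_i(w,\{t\})$, counted with multiplicity. Put
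$$D(w,t)=B(t,\gamma(w,t)),\qquad I(w,t)=\{i:D(w,t)\text{ contains a member of }\Sigma_i(w)\}.$$
Then $|I(w,t)|>s$, and
$$\rho_i(w,\{t\})\le\gamma(w,t)\quad\text{for all but at most $s$ indices }i.\tag{3}$$

Let $k$ range over the numbers $s,2s,4s,\dots$ that are less than $|I|$. Every rational $(w,t)$ satisfies $k<|I(w,t)|\le2k$ for one such $k$.

The relation "$D$ contains a member of $\Sigma(w,b)$" is definable in one of the NIP structures of (F5). So the sets $I(w,t)$ form a system of bounded VC dimension. By (F6) there is a set $R_k\subseteq I$, with $|R_k|\lesssim M/k$, meeting every $I(w,t)$ of size greater than $k$.

Fix $k$ and $j\in R_k$. We shall cover the rational points satisfying
$$k<|I(w,t)|\le2k,\qquad j\in I(w,t),\tag{4}$$
by $2s$-good cells whose number is
$$\lesssim(M/s)^n+(M/k)^n(k/s)^{n+1}.\tag{5}$$

First consider the points satisfying (4) with $\gamma(w,t)=\infty$. For these, $(w,\{t\})\in X_j$. Define $h_i^0(w,\{t\})=h_i(w,t)$, and put $h_i^0(w,A)=\infty$ when $A$ is not a singleton. Cover the rational points of $X_j$ by $\lesssim(M/s)^n$ cells $\Delta$ that are $s$-good for $(h_i^0)$. The sets $\{(w,t):(w,\{t\})\in\Delta\}$ are $s$-good for $(h_i)$ and cover the points in question.

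For the other points, let $Z$ be the set of triples $(w,A,t)$ such that:

- $(w,t)$ is rational and satisfies (4);
- $(w,A)\in X_j$ and $A\subseteq D(w,t)$;
- $\gamma(w,t)$ is finite and admissible for $A$.

By (L1), each remaining point $(w,t)$ comes from a triple in $Z$. For triples in $Z$,
$$i\notin I(w,t)\iff g_i(w,A)<\gamma(w,t).\tag{6}$$
Indeed, since $A\subseteq D(w,t)$, the left side says $\rho_i(w,A)<\gamma(w,t)$. Any such value is admissible for $A$.

**Step 2: aligning all but $O(k)$ functions.** Cover the rational points of $X_j$ by $\lesssim(M/k)^n$ cells that are $(k,L)$-good, with $L$ a constant, for the list
$$g_i,\ G_{i,\mu}\qquad(i\in I,\ \mu\in\mathfrak m/\mathfrak a).$$
This list has length $O(M)$. Fix one of these cells $\Delta$ for which $Z_\Delta=\{(w,A,t)\in Z:(w,A)\in\Delta\}$ is nonempty.

Delete the at most $k$ indices $i$ for which $g_i$ or some $G_{i,\mu}$ is exceptional. Partition the others into at most $L$ classes, according to the alignment class of $g_i$.

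Order each class by decreasing value of $g_i$, breaking ties arbitrarily. By alignment, the same order works at every point of $\Delta$. Delete the first $\lfloor2k\rfloor$ indices of each class, or the whole class if it is shorter. Let $J$ be the set of all deleted indices. Then
$$|J|\le(2L+1)k.$$

For each class $T$ that has not been exhausted, let $i_T$ be its first remaining index. Every $(w,A,t)\in Z_\Delta$ satisfies
$$g_{i_T}(w,A)<\gamma(w,t).$$
Otherwise, by (6), the first $\lfloor2k\rfloor+1$ indices of $T$ would all lie in $I(w,t)$, contradicting (4).

Since $Z_\Delta$ is nonempty, it follows that the functions $g_i$ with $i\in T$ are finite on $\Delta$. For a triple in $Z_\Delta$, the point $t$ and the ball $A$ lie in a common ball of radius $\gamma(w,t)>g_{i_T}(w,A)$. Hence $t\in A[g_{i_T}(w,A),\mu_T]$ for some $\mu_T\in\mathfrak m/\mathfrak a$.

For each of the boundedly many tuples $(\mu_T)_T$ of elements of $\mathfrak m/\mathfrak a$, put
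$$\Omega=\big\{(w,t):\text{for some $A$, }(w,A)\in\Delta\text{ and }t\in A[g_{i_T}(w,A),\mu_T]\text{ for all }T\big\}.$$
These sets cover the image of $Z_\Delta$ in $W\times F$.

We claim that $(h_i)_{i\notin J}$ is $L$-aligned on each $\Omega$. Let $i\in T\setminus J$. On $\Delta$ we have $g_i=g_{i_T}-\delta_i$ for a constant $\delta_i\ge0$. Put $\eta_i=\theta_{\delta_i}\mu_T\in\mathfrak m/\mathfrak a$. If $A$ witnesses $(w,t)\in\Omega$, then (2) gives $t\in A[g_i(w,A),\eta_i]$. By (b),
$$h_i(w,t)=G_{i,\eta_i}(w,A).$$
The label $\eta_i$ does not depend on the point, and the same witness $A$ serves for all $i$. The list $(G_{i,\eta_i})_{i\notin J}$ is $L$-aligned on $\Delta$, so the claim follows.

**Step 3: aligning the functions indexed by $J$.** Keep $\Delta$ and $J$ fixed. For each $\mu\in\Lambda_0$, cover the rational points of $X_j\times\Gamma$ by cells $\Delta'$ that are $s$-good for the list
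$$\sigma_{i,\mu},\ H_{i,\mu}\qquad(i\in J).$$
This list has length $O(k)$, so $\lesssim(k/s)^{n+1}$ cells suffice.

Retain the pair $(\mu,\Delta')$ if some $(w,A,t)\in Z_\Delta$ satisfies
$$(w,A,\gamma(w,t))\in\Delta'\quad\text{and}\quad t\in A[\gamma(w,t),\mu].$$
By (L2), every triple in $Z_\Delta$ satisfies this for some pair. For each retained pair put
$$\Omega'=\big\{(w,t):\text{for some }A,\gamma\text{ with $\gamma$ admissible for $A$, }(w,A,\gamma)\in\Delta'\text{ and }t\in A[\gamma,\mu]\big\}.$$
These sets also cover the image of $Z_\Delta$.

By (a) and (3), a retained cell $\Delta'$ contains a point at which $\sigma_{i,\mu}=0$ for all but at most $s$ indices $i\in J$. Delete those at most $s$ indices. Delete also the at most $s$ indices for which $\sigma_{i,\mu}$ or $H_{i,\mu}$ is exceptional on $\Delta'$.

For every remaining $i\in J$, the function $\sigma_{i,\mu}$ is zero throughout $\Delta'$. Therefore
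$$h_i(w,t)=H_{i,\mu}(w,A,\gamma)$$
whenever $(A,\gamma)$ witnesses $(w,t)\in\Omega'$. So $\Omega'$ is $2s$-good for $(h_i)_{i\in J}$.

The intersections $\Omega\cap\Omega'$ thus cover the image of $Z_\Delta$ and are $2s$-good for the whole list. There are $\lesssim(k/s)^{n+1}$ of them for each $\Delta$. This proves (5).

**Step 4: counting.** Summing (5) over $j\in R_k$ gives
$$\lesssim\frac Mk\left[\Big(\frac Ms\Big)^n+\Big(\frac Mk\Big)^n\Big(\frac ks\Big)^{n+1}\right]\le2\Big(\frac Ms\Big)^{n+1}$$
cells, since $k\ge s$. There are at most $\log(2M/s)$ values of $k$. ∎

**Theorem 4.2.** *For all $a,c\ge0$, the space $F^a\times\Gamma^c$ has exponent $a+c$.*

*Proof.* Use induction on $a$, for all $c$ simultaneously. Lemma 3.2 is the case $a=0$, and Proposition 4.1 is the inductive step. ∎

## 5. Proofs of the main results

### Proof of Theorem 1.1

In (V), extend $E$ to $F$ using its quantifier-free definition. This does not change its $K$-points. We may assume $Y\neq\emptyset$.

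For $y\in Y$, let $h_y$ be $0$ on $E_y$ and $\infty$ elsewhere. Apply Theorem 4.2 to $F^d$ with $M=|Y|$ and $s=|Y|/r$. If $h_y$ is nonexceptional on a cell, then $E_y$ does not cross that cell. Intersecting the cells with $K^d$ gives the cover. In (P) the cells lie in a fixed definable family, by Definition 3.1.

Now let $X\subseteq K^d$ be definable, in setting (P). By topological cell decomposition [CDL, Lemma 3.1], $X$ is a finite union of definable sets, each mapped homeomorphically by a coordinate projection onto an open subset of some $K^e$. Here $e\le\dim X$, because $\dim X$ is by definition the largest $e$ for which a coordinate projection of $X$ has interior in $K^e$. Transport $E$ along each projection, apply the result in $K^e$, and pull the cover back. ∎

### Proof of Theorem 1.2

Apply Theorem 1.1 with $r=2N$. No cell is crossed, so all points of a cell determine the same subset of $Y$. This gives the upper bound.

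For the lower bound, let $e=\dim X\ge1$; the case $e=0$ is trivial. The projection of $X$ to some coordinates $i_1,\dots,i_e$ contains a product of $e$ infinite sets. Choose pairwise disjoint subsets $Y_1,\dots,Y_e$ of these factors, each of size $\lfloor N/e\rfloor$. The relation
$$x_{i_1}=y\ \vee\ \dots\ \vee\ x_{i_e}=y$$
cuts out at least $\lfloor N/e\rfloor^e$ subsets of $Y_1\cup\dots\cup Y_e$.

Finally, take $X=K^d$ and regard $x$ as the parameter variable. This gives $\operatorname{vc}(d)=d$. ∎

The same example shows that the exponent $d$ in Theorem 1.1 is optimal in both settings.

### Proof of Theorem 1.3

This is the usual passage from cuttings to incidence bounds (compare [CGS, FPSSZ]). Here $\lesssim$ hides a factor $C\log^C(m+n)$. For $P'\subseteq P$ and $Q'\subseteq Q$, write $\mathcal I(P',Q')=|E\cap(P'\times Q')|$.

We first note a consequence of Theorem 1.1.

> **(†)** If $|P'|=j$ and $1\le g\le j$ is an integer, then some $g$-element subset of $P'$ is crossed by $E_y$ for $\lesssim|Q'|(g/j)^{1/d}$ elements $y\in Q'$.

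To see this, let $C\ge1$ be the constant of Theorem 1.1, and define $r$ by $r^d=j/(gC\log^C(2j))$. If $r<1$, the assertion is trivial. Otherwise $1\le r\le j$, so the cover has at most $j/g$ cells. One of them contains at least $g$ points of $P'$. The statement with the two sides interchanged holds with $d'$ in place of $d$.

Next we prove the weaker bound
$$\mathcal I(P',Q')\lesssim|P'|\,|Q'|^{1-1/e}+|Q'|.\tag{7}$$
If $e=a$, this is the Kővári–Sós–Turán theorem [KST].

Suppose $e=d'$, and let $j=|Q'|\ge a'$. By (†) with the sides interchanged, some $a'$-element subset of $Q'$ is crossed by the neighbourhoods of $\lesssim|P'|j^{-1/e}$ points of $P'$. It is contained in fewer than $a$ such neighbourhoods. So some element of $Q'$ has degree $\lesssim|P'|j^{-1/e}+1$. This degree bound is trivial when $j<a'$. Removing such elements one at a time and summing gives (7).

Now remove points from $P$ one at a time, as long as the number $j$ of remaining points exceeds $\max(a,n^{1/e})$. At each stage put
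$$g_0=(n^d/j)^{1/(de-1)},\qquad g=\max(a,\lceil g_0\rceil).$$
Since $j>n^{1/e}$, we have $g_0<j$, and so $g\le j$. By (†), there is a set $G$ of $g$ remaining points such that the number of $y\in Q$ with $E_y$ crossing $G$ is
$$\lesssim n(g/j)^{1/d}=g_0^{\,e-1/d}g^{1/d}\le g^e.$$
Since $g\ge a$, fewer than $a'$ elements $y\in Q$ satisfy $G\subseteq E_y$. Applying (7) to $G$ and the crossing elements gives $\mathcal I(G,Q)\lesssim g^e$. Hence some point of $G$ has degree
$$\lesssim g^{e-1}\lesssim1+(n^d/j)^{\frac{e-1}{de-1}}.$$
Remove that point.

Since $0\le\frac{e-1}{de-1}\le1$, the degrees of all removed points sum to
$$\lesssim m+m^{\frac{e(d-1)}{de-1}}\,n^{\frac{d(e-1)}{de-1}}.$$
At most $\max(a,n^{1/e})$ points are left at the end. By (7), they contribute $\lesssim n$. ∎

### Proof of Corollary 1.4

Vertical lines contribute at most $m$ incidences. For the other lines, apply Theorem 1.3 to the relation $x_2=y_1x_1+y_2$, with $d=d'=a=a'=2$.

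For the second assertion we use Elekes's argument [Ele]. Put $P=(A+A)\times AA$. Consider the lines $x_2=\alpha(x_1-\beta)$ with $\alpha\in A\setminus\{0\}$ and $\beta\in A$. There are between $|A|^2/2$ and $|A|^2$ of them, and each contains at least $|A|$ points of $P$. Since $|A|^2\le|P|\le|A|^4$, the incidence bound gives
$$|A|^3\lesssim|P|^{2/3}|A|^{4/3}+|P|,$$
where $\lesssim$ hides a constant times a power of $\log|A|$. Therefore $|A+A|\,|AA|=|P|\gtrsim|A|^{5/2}$. ∎

## References

- **[And]** A. Anderson, *Combinatorial bounds in distal structures*, arXiv:2104.07769.
- **[ADHMS]** M. Aschenbrenner, A. Dolich, D. Haskell, D. Macpherson, S. Starchenko, *Vapnik–Chervonenkis density in some theories without the independence property, I*, Trans. Amer. Math. Soc. 368 (2016), 5889–5949.
- **[BP]** S. Basu, D. Patel, *VC density of definable families over valued fields*, arXiv:1804.06429.
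- **[BM]** M. Bays, J.-F. Martin, *Incidence bounds in positive characteristic via valuations and distality*, Ann. H. Lebesgue 6 (2023), 627–641.
- **[BJ]** T. F. Bloom, T. G. F. Jones, *A sum-product theorem in function fields*, Int. Math. Res. Not. (2014).
- **[Bob]** A. Bobkov, *Computations of Vapnik–Chervonenkis density in various model-theoretic structures*, thesis, UCLA, 2017.
- **[CGS]** A. Chernikov, D. Galvin, S. Starchenko, *Cutting lemma and Zarankiewicz's problem in distal structures*, Selecta Math. 26 (2020).
- **[CS]** K. Clarkson, P. Shor, *Applications of random sampling in computational geometry, II*, Discrete Comput. Geom. 4 (1989).
- **[Clu]** R. Cluckers, *Presburger sets and P-minimal fields*, J. Symbolic Logic 68 (2003).
- **[CL]** R. Cluckers, E. Leenknegt, *A version of p-adic minimality*, J. Symbolic Logic 77 (2012).
- **[CDL]** P. Cubides Kovacsics, L. Darnière, E. Leenknegt, *Topological cell decomposition and dimension theory in P-minimal fields*, J. Symbolic Logic 82 (2017).
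- **[CD]** P. Cubides Kovacsics, F. Delon, *Definable completeness of P-minimal fields and applications*, arXiv:2007.07521.
- **[Den]** J. Denef, *p-adic semi-algebraic sets and cell decomposition*, J. Reine Angew. Math. 369 (1986).
- **[vdD]** L. van den Dries, *Algebraic theories with definable Skolem functions*, J. Symbolic Logic 49 (1984).
- **[Ele]** G. Elekes, *On the number of sums and products*, Acta Arith. 81 (1997).
- **[FPSSZ]** J. Fox, J. Pach, A. Sheffer, A. Suk, J. Zahl, *A semi-algebraic version of Zarankiewicz's problem*, J. Eur. Math. Soc. 19 (2017).
- **[HH]** Y. Halevi, A. Hasson, *Eliminating field quantifiers in strongly dependent henselian fields*, arXiv:1707.03188.
- **[HM]** D. Haskell, D. Macpherson, *A version of o-minimality for the p-adics*, J. Symbolic Logic 62 (1997).
- **[HW]** D. Haussler, E. Welzl, *ε-nets and simplex range queries*, Discrete Comput. Geom. 2 (1987).
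- **[KST]** T. Kővári, V. T. Sós, P. Turán, *On a problem of K. Zarankiewicz*, Colloq. Math. 3 (1954).
- **[Lew]** M. Lewko, *A Szemerédi–Trotter theorem in arbitrary fields*, arXiv:2609.27023.
- **[Tar]** M. Tartarotti, *Relative distality and incidence bounds in positive characteristic*, arXiv:2610.37532.
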